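\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathcal R}
\newcommand{\U}{\mathcal U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}

\title[Group factors elementarily equivalent to $\R$]{No nonamenable group factor is elementarily equivalent to the hyperfinite II$_1$ factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

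\begin{document}

\begin{abstract}
We prove that the von Neumann algebra of a group $G$ can be elementarily equivalent to the hyperfinite II$_1$ factor only if $G$ is amenable, and that the same holds for every tracial crossed product by $G$. This identifies the amenable ICC groups whose first-order theory determines that of their von Neumann algebra. The proof also shows that tensor products of II$_1$ factors do not preserve elementary equivalence, which answers a question of Jekel.
\end{abstract}
\maketitle

\section{Introduction}

The \textbf{group von Neumann algebra} $L(G)$ of a discrete group $G$ is the von Neumann algebra generated by its left regular representation. It is a II$_1$ factor exactly when $G$ is \textbf{ICC}, by which we mean that $G\neq\{e\}$ and that $\{e\}$ is its only finite conjugacy class. We write $\R$ for the \textbf{hyperfinite II$_1$ factor}. By Connes' theorem \cite{connes}, a countable ICC group $G$ satisfies $L(G)\cong\R$ if and only if it is amenable.

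Tracial von Neumann algebras $M$ and $N$ are \textbf{elementarily equivalent}, written $M\equiv N$, if every sentence of continuous logic takes the same value in both or, equivalently, if they have isomorphic ultrapowers \cite{mtoa2}. This relation does not preserve amenability. Indeed, every separable algebra that embeds in an ultrapower of $\R$ is contained in a separable factor $N\equiv\R$ \cite{mtoa3}.

We show that, for group factors, Connes' characterization nevertheless holds up to elementary equivalence:

\begin{thm}\label{main}
For any group $G$, we have $L(G)\equiv\R$ if and only if $G$ is amenable and ICC.
\end{thm}

The substantial direction is the case $B=\mathbb C$ of the following:

\begin{thm}\label{crossed}
Suppose that $G$ acts on a tracial von Neumann algebra $B$ by trace-preserving automorphisms. If $B\rtimes G\equiv\R$, then $G$ is amenable.
\end{thm}

Thus $\R$ is the only separable model of its theory that is a group factor or a group measure space factor.

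Earlier work separates particular classes of group factors, using property Gamma and the McDuff property \cite{mtoa3,goldbring}, finer properties of central sequences \cite{BCI}, or deformation/rigidity \cite{peterson}. The closest result that applies to all groups is Ma's theorem \cite{ma} that an ultrapower of $\R$ embeds in no $L(G)$. That proof uses countable saturation, which separable II$_1$ factors never have, and it is open whether every separable II$_1$ factor embeds in a group factor \cite{CDI,ma}. We replace saturation by a weak, computable form of it that holds in \emph{every} $N\equiv\R$. Property (T) then allows a computation to diagonalize against the comultiplication of an unknown group.

Section 2 proves this form of saturation, and Section 3 proves the two theorems. Section 4 treats tensor products. In Section 5 we return to Goldbring's example \cite{goldbring} of elementarily equivalent groups with inequivalent von Neumann algebras, and find all amenable ICC groups that occur in such an example.

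\section{Definable families of matrices}

All subalgebras and embeddings are unital, $M_d$ denotes $M_d(\mathbb C)$, and $\tau$ is the normalized trace. The distance between tuples is $\|\bar x-\bar y\|_2:=\max_l\|x_l-y_l\|_2$. Variables in continuous formulas range over the unitary group, which is a definable set. Unless stated otherwise, a polynomial is a noncommutative $*$-polynomial with rational coefficients. Ultrafilters $\U$ are countably incomplete, and ``almost all'' refers to $\U$.

\begin{defn}
An \textbf{effective family} is a sequence $S$ of sets $S_d\subseteq U(d)^k$, $d\geq1$, not all empty, such that $S_d$ is defined in the ordered field $\mathbb R$ by a formula without parameters that can be computed from $d$. We set
$$S(\R):=\{\pi(\bar a) : d\geq 1,\ \bar a\in S_d,\ \pi:M_d\to\R\text{ an embedding}\},$$
and we let $S(\R)^\U$ be the set of tuples in $\R^\U$ that have representatives in $S(\R)$.
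\end{defn}

The aim of this section is to prove:

\begin{thm}\label{definable}
If $S$ is an effective family, then $\dist(\,\cdot\,,S(\R))$ is a uniform limit on $U(\R)^k$ of formulas without parameters.
\end{thm}

We will code arbitrary finite structures in $\R$ with a bounded number of parameters. The first step uses quantum expanders \cite{hastings} to define matrix subalgebras, as Alekseev and Thom do in matrix ultraproducts. The following explicit form is \cite[Lemma 3.1]{AT}.

\begin{fact}\label{expander}
For every $m$, there are $v_1,v_2\in U(m)$ such that, for all $z\in M_m$,
$$\|z-\tau(z)\|_2^2\leq2\|[z,v_1]\|_2^2+2\|[z,v_2]\|_2^2.$$
\end{fact}

Call a unitary $c$ \textbf{regular of order $m$} if $c^m=1$ and $\tau(c^a)=0$ for $0<a<m$. Any two such unitaries in a finite factor are conjugate. The next proof is a version of the linearity test of \cite{BLR}.

\begin{lem}\label{cyclic}
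There is a formula $\varphi(x,\bar y)\geq0$ such that, for every regular unitary $c\in\R$ of any order, there are parameters $\bar y$ with $\varphi(x,\bar y)=\min_a\|x-c^a\|_2$ for all $x\in U(\R)$.
\end{lem}

\begin{proof}
We may suppose that $\R=M_m\otimes M_m\otimes\R_0$ and that $c$ is the shift $\xi_j\mapsto\xi_{j+1}$, $j\in\Z/m$, in the first factor $C=M_m$. Let $s\in C$ be given by $s\xi_j=\exp(2\pi ij/m)\xi_j$, so that the $c^as^b$ form an orthonormal basis of $C$. Let $F\in M_m\otimes M_m$ be the flip, and let $W(\xi_j\otimes\xi_l):=\xi_j\otimes\xi_{j+l}$. Then $W(c^as^b\otimes1)W^*=c^as^b\otimes c^a$. With $v_1,v_2\in C$ as in Fact \ref{expander}, put
\begin{align*}
g(x)&:=\sup_w\big(\|[x,w]\|_2-4\max_j\|[w,v_j]\|_2\big),\\
h(x)&:=\big(2\|xFxF-WxW^*\|_2^2+12g(x)\big)^{1/2}.
\end{align*}
Fact \ref{expander} gives $\|w-E_{C'\cap\R}(w)\|_2\leq2\max_j\|[w,v_j]\|_2$ for $w\in\R$. Hence $g$ vanishes on $U(C)$, and $h$ vanishes on the powers of $c$.

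Now fix $x\in U(\R)$ and write $x_0:=E_C(x)=\sum x_{ab}c^as^b$. Averaging over $w\in U(C'\cap\R)$ shows that $\|x-x_0\|_2\leq g(x)$. Therefore $\langle xFxF,WxW^*\rangle$ is within $3g(x)$ of
$$\langle x_0\otimes x_0,W(x_0\otimes1)W^*\rangle=\sum_{a,b}|x_{ab}|^2x_{a0}.$$
The real part of this sum is at most $\max(0,\max_a\re x_{a0})$. If $t:=\min_a\|x-c^a\|_2$, then $t^2=2-2\max_a\re x_{a0}$, and so $h(x)^2\geq2\min(2,t^2)\geq t^2$. We can thus take $\varphi:=\inf_{x'}(\|x-x'\|_2+h(x'))$, with $\bar y=(v_1,v_2,F,W)$.
\end{proof}

Next we show that a single polynomial can look up the entries of any table.

\begin{lem}\label{table}
For each $k\geq1$, there is a polynomial $p_k(x_1,\ldots,x_k,\bar y)$, whose values at unitaries have norm at most $2$, with the following property. If $c\in M_d$ is regular of order $m$ and $t:(\Z/m)^k\to U(d)$ is any function, then there are unitaries $\bar y$ in some matrix algebra $M_D\supseteq M_d\otimes1$ such that
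$$p_k(c^{i_1},\ldots,c^{i_k},\bar y)=t(i_1,\ldots,i_k)\quad\text{for all }i_1,\ldots,i_k.$$
\end{lem}

\begin{proof}
Put $K:=(\Z/m)^k$, $A:=M_d\otimes M_2$ and $M_D:=A\otimes A^{\otimes K}\otimes\mathbb B(\ell^2K)$. For $i\in K$, let $V(i)$ act trivially on the first factor, move each slot $j$ of $A^{\otimes K}$ to the slot $j-i$, and act on $\ell^2K$ by the regular representation. The images under $V$ of the standard generators of $K$ are regular of order $m$. Hence $V(i)=\prod_lw_lc^{i_l}w_l^*$ for suitable $w_1,\ldots,w_k\in U(D)$.

Let $Y\in A^{\otimes K}$ be the elementary tensor with $\diag(t(j),1)$ in slot $j$, and let $F$ exchange the first factor $A$ with slot $0$. Then $a:=FV(i)YV(i)^*F$ is the tensor product of $\diag(t(i),1)$, in the first factor, with a unitary in the other factors. In the first factor, take $X:=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $Z:=\diag(1,-1)$. Then
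$$b:=aXa^*=\begin{pmatrix}0&t(i)\\t(i)^*&0\end{pmatrix},\qquad t(i)=\tfrac12(1+Z)bX+\tfrac12(1-Z)Xb.$$
The last expression is the required polynomial, with $\bar y=(\bar w,Y,F,X,Z)$.
\end{proof}

A formula can only check a table up to a fixed error, so we need a stability result. Dimension-free Ulam stability of matrix algebras is due to Alekseev and Thom \cite{ulam}; see also \cite{DBT}. We prove the version that we use, following the averaging method of \cite{DOT}. The isolation of the standard representation of $U(d)$, on which the proof rests, goes back to Rider (see \cite{pisier}).

\begin{lem}\label{stable}
For every $\epsilon>0$, there is $\eta>0$ such that the following holds for all $d$. If $f:U(d)\to U(\R)$ is Borel and
$$\|f(uv)-f(u)f(v)\|_2\leq\eta,\qquad|\tau(f(u))-\tau(u)|\leq\eta$$
for all $u,v$, then there is an embedding $\pi:M_d\to\R$ with $\|\pi(u)-f(u)\|_2\leq\epsilon$ for all $u\in U(d)$.
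\end{lem}

\begin{proof}
Assume $\eta\leq1$; all implied constants will be absolute. Let $\mathcal M:=\mathbb B(L^2(U(d)))\vt\R$, with its usual semifinite trace $\Tr$. Let $q$ be the projection onto the constant functions, tensored with $1$, and identify $q\mathcal Mq$ with $\R$. View $f$ as a unitary in $L^\infty(U(d))\vt\R$ and put $V:=fq$. If $\varrho$ is the right regular representation, then
$$\|\varrho(u)V-Vf(u)\|_2\leq\eta,\qquad|\Tr(V^*\varrho(u)V)-\tau(u)|\leq2\eta.$$

At a suitable time, the heat kernel measure on $U(d)$ acts in the irreducible representation of highest weight $\lambda_1\geq\cdots\geq\lambda_d$ as the scalar $\exp(-c(\lambda))$, where
$$c(\lambda)=\frac1d\Big(\sum_i\lambda_i^2+\sum_{i<j}(\lambda_i-\lambda_j)\Big).$$
The standard representation has $c(\lambda)=1$. Any other $\lambda$ with $\sum\lambda_i=1$ has $\lambda_1\geq1$ and $\lambda_d\leq-1$, whence $c(\lambda)\geq\frac1d(2+(d-1)(\lambda_1-\lambda_d))\geq2$. Convolve the heat kernel measure with the measure on the center $\{\zeta1:|\zeta|=1\}$ that has density $\bar\zeta$ with respect to Haar measure. The result has total variation at most $1$. It acts as $\exp(-1)$ in the standard representation, and as a scalar in $[0,\exp(-2)]$ in every other irreducible representation.

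Let $z$ be the isotypic projection of $\varrho$ for the standard representation. Integrating the trace estimate against this measure gives
$$\|(1-z)V\|_2^2\leq\frac{2\eta}{\exp(-1)-\exp(-2)}\leq9\eta.$$

Put $P:=VV^*$ and $T:=z\int\varrho(u)P\varrho(u)^*\,du$. Then $\|T-P\|_2\leq2\eta+3\sqrt\eta$. Since $Q:=1_{[1/2,1]}(T)$ is a projection nearest to $T$, we have $\|Q-P\|_2=O(\sqrt\eta)$ and $|\Tr(Q)-1|\leq\|Q-P\|_2^2=O(\eta)$. Now $Q$ belongs to the II$_1$ factor $z\mathcal Mz\cap\varrho(U(d))'$, whose unit has trace $d^2$. We may enlarge or shrink $Q$ in this factor so that $\Tr(Q)=1$, keeping $\|Q-P\|_2=O(\sqrt\eta)$.

Extend the polar part of $QV$ to a partial isometry $W$ from $q$ to $Q$. Then
$$\|W-V\|_2\leq\|q-V^*QV\|_2+\|QV-V\|_2\leq2\|Q-P\|_2.$$
The representation $\pi(u):=W^*\varrho(u)W$ is therefore uniformly within $O(\sqrt\eta)$ of $f$. As $Q\leq z$, it extends to an embedding of $M_d$.
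\end{proof}

Our last ingredient comes from finite model theory.

\begin{fact}\label{fagin}
Let $\mathcal C$ be a computably enumerable, isomorphism-closed class of nonempty finite structures in a finite relational language. Then there is a first-order sentence $\sigma$, in a larger finite relational language with a new unary symbol $I$, such that $\mathcal C$ consists exactly of the structures obtained from finite models of $\sigma$ by restricting to $I$ and forgetting the new symbols.
\end{fact}

This follows by padding from Fagin's theorem \cite{fagin} that every NP class of finite structures is definable in existential second-order logic. Indeed, consider the structures $A$ whose restriction to $I$ is isomorphic to a structure listed in the first $|A|$ steps of the computation enumerating $\mathcal C$. They form an NP class.

\begin{proof}[Proof of Theorem \ref{definable}]
Fix $\epsilon\in(0,1)$. We will find $\beta>0$ and a formula $\psi(\bar u)\geq0$, vanishing on $S(\R)$, such that $\psi(\bar u)<\beta$ implies $\dist(\bar u,S(\R))\leq2\epsilon$. This suffices, for then $\inf_{\bar v}(\|\bar u-\bar v\|_2+2\psi(\bar v)/\beta)$ is within $2\epsilon$ of $\dist(\bar u,S(\R))$.

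Take $\eta$ from Lemma \ref{stable}, a rational $\alpha$ with $0<\alpha\leq\min(\epsilon,\eta)/20$, and a finite set $\Omega\subseteq\mathbb Q(i)$ that is $\alpha$-dense in the closed unit disc. Let $\mathcal C$ be the class of finite structures $(I;T,(P_\omega)_{\omega\in\Omega},(C_j)_{j\leq k})$ for which there are $d$, a tuple $\bar a\in S_d$, and a map $\iota:I\to U(d)$ with $\alpha$-dense image, such that
\begin{align*}
T(i,i',i'')&\iff\|\iota(i)\iota(i')-\iota(i'')\|_2\leq3\alpha,\\
P_\omega(i)&\iff|\tau(\iota(i))-\omega|\leq\alpha,\\
C_j(i)&\iff\|\iota(i)-a_j\|_2\leq\alpha.
\end{align*}
For a given structure and a given $d$, this is decidable by Tarski's decision procedure for the real field. So $\mathcal C$ is computably enumerable; let $\sigma$ be as in Fact \ref{fagin}.

\emph{The formula.} Let $\Lambda\geq1$ be a Lipschitz constant, on tuples of unitaries, for all $p_n$ with $n$ the arity of a symbol in the language of $\sigma$. Put $\beta:=\alpha/(20\Lambda)$. Using disjoint tuples of parameter variables, write
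$$f(x):=\varphi(x,\bar y_0),\qquad t(x):=p_1(x,\bar y_1),\qquad g_P(\bar x):=\re\tau(p_n(\bar x,\bar y_P))$$
for each $n$-ary symbol $P$. Fix continuous $\chi,\chi_0:\mathbb R\to[0,1]$ such that $\chi$ is $0$ on $(-\infty,\frac13]$ and $1$ on $[\frac23,\infty)$, while $\chi_0$ is $1$ on $(-\infty,\beta]$ and $0$ on $[2\beta,\infty)$. Translate first-order formulas $\phi$ into continuous formulas $\phi^\circ$ by
\begin{gather*}
P(\bar x)^\circ:=\chi(g_P(\bar x)),\qquad(x=x')^\circ:=1-\chi(\|x-x'\|_2),\\
(\neg\phi)^\circ:=1-\phi^\circ,\qquad(\phi_1\wedge\phi_2)^\circ:=\min(\phi_1^\circ,\phi_2^\circ),\\
(\exists x\,\phi)^\circ:=\sup_x\min(\chi_0(f(x)),\phi^\circ).
\end{gather*}
Let $\psi(\bar u)$ be the infimum, over all the parameters, of the maximum of $0$ and the following finitely many formulas:
\begin{enumerate}
\item[(a)] $\sup_{x,x'}\big(\min(\|x-x'\|_2,1-\|x-x'\|_2)-f(x)-f(x')\big)$;
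\item[(b)] $\sup_x\inf_{x'}\max\big(f(x'),\|x-x'\|_2-f(x)\big)$;
\item[(c)] $\sup_{\bar x}\big(1-|g_P(\bar x)|-\Lambda\max_lf(x_l)\big)$, for each symbol $P$;
\item[(d)] $1-\sigma^\circ$;
\item[(e)] $\sup_{\bar x}\min\big(\chi_0(\max_lf(x_l)),P(\bar x)^\circ,h_P(\bar x)\big)$, for $P$ among $I$, $T$, $P_\omega$, $C_j$, where
\begin{align*}
h_I&:=\|t(x_1)^*t(x_1)-1\|_2-\alpha,\\
h_T&:=\|t(x_1)t(x_2)-t(x_3)\|_2-4\alpha,\\
h_{P_\omega}&:=|\tau(t(x_1))-\omega|-2\alpha,\\
h_{C_j}&:=\|t(x_1)-u_j\|_2-2\alpha.
\end{align*}
\end{enumerate}

\emph{Decoding the parameters.} Suppose that (a)--(c) have values less than $\beta$, and let $A_0:=\{x:f(x)<2\beta\}$. By (a), distances in $A_0$ are either less than $5\beta$ or greater than $1-5\beta$. The first alternative is thus an equivalence relation; let $A$ be the set of classes. By (b), $A$ is nonempty and each class $i$ has a member $x_i$ with $f(x_i)<\beta$. By (c), $|g_P|>\frac23$ on tuples from $A_0$. As $5\Lambda\beta<1$, the sign of $g_P$ depends only on the classes of its arguments. Interpret $P$ in $A$ as the relation $g_P>0$. By induction, $\phi^\circ$ takes the value $1$ or $0$ at a tuple from $A_0$ according as $\phi$ is true or false of its classes.

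We claim that $A$ is finite. Choose a matrix subalgebra $C\subseteq\R$ that approximates $\bar y_0$ so well that $|f(wxw^*)-f(x)|<\beta$ for all unitaries $x\in\R$ and $w\in C'\cap\R$. This is possible since $f(wxw^*)=\varphi(x,w^*\bar y_0w)$. The orbit of $x_i$ under $U(C'\cap\R)$ is then a connected subset of $A_0$, so it lies in the class $i$. Averaging gives $\|x_i-E_C(x_i)\|_2\leq5\beta$. The points $E_C(x_i)$ are therefore $(1-15\beta)$-separated in the compact unit ball of $C$, proving the claim.

\emph{The formula vanishes on $S(\R)$.} Let $\bar u=\pi(\bar a)$ with $\bar a\in S_d$. Choose a member of $\mathcal C$ witnessed by $\bar a$ and some $\iota$, and a finite model of $\sigma$ that yields it. Identify the universe of this model with $\Z/m$. Take $c$ regular of order $m$ in a matrix subalgebra of $\R$ containing $\pi(M_d)$. Lemmas \ref{cyclic} and \ref{table} provide parameters such that $f$ is the distance to the powers of $c$, such that $g_P(c^{i_1},\ldots,c^{i_n})$ is $1$ or $-1$ according as $P(i_1,\ldots,i_n)$ holds or fails, and such that $t(c^i)=\pi(\iota(i))$ for $i\in I$.

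Distinct powers of $c$ are at distance $\sqrt2$, so (a)--(c) are nonpositive. The decoded structure is the given model, so (d) is $0$. Finally, (e) is nonpositive because $\|x-c^i\|_2<2\beta$ implies $\|t(x)-t(c^i)\|_2\leq\alpha/10$.

\emph{Small values occur only near $S(\R)$.} Suppose that (a)--(e) all have values less than $\beta$. The decoded structure is a finite model of $\sigma$, so its restriction to $I$ belongs to $\mathcal C$, with witnesses $d,\bar a,\iota$. By (e), $h_P<\alpha$ at each tuple of representatives satisfying $P$. In particular, polar decomposition gives unitaries $w_i$, $i\in I$, with $\|w_i-t(x_i)\|_2\leq2\alpha$.

Choose a Borel map $v\mapsto i(v)$ from $U(d)$ to $I$ with $\|v-\iota(i(v))\|_2\leq\alpha$. Then $T(i(v),i(v'),i(vv'))$ and $C_j(i(a_j))$ hold, as does $P_\omega(i(v))$ for some $\omega$. It follows that
\begin{gather*}
\|w_{i(v)}w_{i(v')}-w_{i(vv')}\|_2\leq13\alpha,\qquad|\tau(w_{i(v)})-\tau(v)|\leq7\alpha,\\
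\|w_{i(a_j)}-u_j\|_2\leq5\alpha.
\end{gather*}
By Lemma \ref{stable}, some embedding $\pi$ satisfies $\|\pi(\bar a)-\bar u\|_2\leq\epsilon+5\alpha\leq2\epsilon$.
\end{proof}

Here is the promised substitute for saturation.

\begin{cor}\label{transfer}
Let $N\preceq\R^\U$ be an elementary subalgebra and $S$ an effective family. Suppose that $(\bar a,\bar b)\in S(\R)^\U$ and that $\bar a$ lies in $N$. Then there are tuples $(\bar a',\bar b')\in S(\R)^\U$, lying entirely in $N$, with $\bar a'$ arbitrarily close to $\bar a$.
\end{cor}

\begin{proof}
The formulas given by Theorem \ref{definable} converge uniformly, in every model of the theory of $\R$, to a predicate $P$. By \L o\'s' theorem, its zero set in $\R^\U$ is $S(\R)^\U$. The condition
$$\sup_{\bar x}\inf_{\bar x'}\max\big(P(\bar x'),\|\bar x-\bar x'\|_2-P(\bar x)\big)=0$$
holds in $\R$, hence in $N$. Applying it repeatedly with summable errors, we see that a tuple in $N$ with $P<\epsilon$ is within $\epsilon$ of a zero of $P$ in $N$. It remains to observe that $\inf_{\bar y}P(\bar a,\bar y)$ is $0$ in $\R^\U$, and therefore in $N$.
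\end{proof}

\section{Proof of the main result}

We will study all embeddings $\theta:N\to N\vt N$, where $N\equiv\R$. Such embeddings automatically preserve the trace. The example to keep in mind is the comultiplication $v_g\mapsto v_g\otimes v_g$ of a group factor, whose use in rigidity problems is familiar from \cite{IPV}.

\begin{defn}
For a tracial von Neumann algebra $M$, let $\mathcal T_r(M)$ be the set of sums $\sum_{l=1}^ra_l\otimes b_l$ with $a_l,b_l$ contractions in $M$. For $x\in M\vt M$, put
$$\err_r(x):=\inf\{\|x-\xi\|_2:\xi\in\mathcal T_r(M)\}.$$
A subset of $M\vt M$ is \textbf{tame} if $\err_r\to0$ uniformly on it.
\end{defn}

The functions $\err_r$ are $1$-Lipschitz and decrease pointwise to $0$. So $\|\cdot\|_2$-compact sets are tame, as are closures and sums of tame sets. By applying conditional expectations, we see that $\err_r(x)$ does not change when $M$ is enlarged. If $N\subseteq\R^\U$, we regard $N\vt N$ as a subalgebra of $(\R\vt\R)^\U$. Then
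\begin{equation}\label{los}
\err_r(x)=\lim_\U\err_r(x_i)\quad\text{for }x=(x_i)_\U\in N\vt N,
\end{equation}
since both sides equal the distance from $x$ to $\mathcal T_r(\R^\U)$.

\begin{lem}\label{product}
Let $p$ be a polynomial that is $\Lambda$-Lipschitz on tuples of contractions, and let $\eta>0$ be rational. There is a computable function $\kappa:\mathbb N\to\mathbb N$ such that, whenever $\bar x$ is a tuple of contractions in $M\vt M$ with $\err_r(x_l)<\eta$ for all $l$, we have $\err_{\kappa(r)}(p(\bar x))\leq2\Lambda\eta$.
\end{lem}

\begin{proof}
Take $\xi_l\in\mathcal T_r(M)$ within $\eta$ of $x_l$. With $h(s):=\min(1,s^{-1/2})$, the element $\xi_lh(\xi_l^*\xi_l)$ is the point of the unit ball nearest to $\xi_l$ in $\|\cdot\|_2$. By convexity of the ball, it too is within $\eta$ of $x_l$. From $r$, compute a rational polynomial $h_r$ with $0\leq h_r\leq h\leq h_r+\eta/r$ on $[0,r^2]$. Then $\zeta_l:=\xi_lh_r(\xi_l^*\xi_l)$ is a contraction within $2\eta$ of $x_l$. Expanding $p(\bar\zeta)$ into elementary tensors shows that it belongs to $\mathcal T_{\kappa(r)}(M)$, for a number $\kappa(r)$ computable from $r$.
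\end{proof}

From now on, $\Gamma:=\SL_3(\Z)$. Let $\Sigma$ be its generating set of elementary matrices $1\pm e_{jl}$, $j\neq l$. Let $\Gamma_\ell$ be the ball of radius $\ell$ for this generating set, and put $\gamma:=1+e_{12}$. A map $\Phi:\Gamma\to M$ is \textbf{positive definite} if all finite matrices $[\Phi(g^{-1}h)]_{g,h}$ are positive. We use property (T) in the manner of Connes and Jones \cite{CJ}:

\begin{lem}\label{rigid}
For every $\eta>0$, there is $\epsilon>0$ with the following property. Let $M$ be a tracial von Neumann algebra, $\sigma:\Gamma\to U(M)$ a homomorphism, and $\Phi:\Gamma\to M$ a positive definite map with $\Phi(e)=1$. If $\|\Phi(s)-\sigma(s)\|_2\leq2\epsilon$ for $s\in\Sigma$, then $\|\Phi(g)-\sigma(g)\|_2\leq\eta$ for all $g\in\Gamma$.
\end{lem}

\begin{proof}
The function $\phi(g):=\tau(\Phi(g)\sigma(g)^*)$ is positive definite, since $\phi(g^{-1}h)=\tau(\sigma(g)\Phi(g^{-1}h)\sigma(h)^*)$. Also, $\phi(e)=1$ and $|1-\phi|\leq2\epsilon$ on $\Sigma$. As $\Gamma$ has property (T) \cite{BHV}, a small enough $\epsilon$ forces $|1-\phi|\leq\eta^2/2$ on all of $\Gamma$. Since $\Phi(g)$ is a contraction, $\|\Phi(g)-\sigma(g)\|_2^2\leq2-2\re\phi(g)\leq\eta^2$.
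\end{proof}

We identify a representation $\rho$ of $\Gamma$ with the tuple $(\rho(s))_{s\in\Sigma}$. For $m\geq2$, a representation in a finite factor $M$ has \textbf{level $m$} if it is obtained from the regular representation of $\SL_3(\Z/m)$ by embedding $\mathbb B(\ell^2\SL_3(\Z/m))$ into $M$. In that case $\rho(\gamma)$ is regular of order $m$. A representation in $\R^\U$ has \textbf{infinite level} if it is the ultraproduct of representations in $\R$ whose levels tend to infinity along $\U$.

The next proposition is the heart of the proof. If it failed, a table could send each $\rho(\gamma)^n$ to a power whose image under $\theta$ is far harder to approximate, contradicting Lemma \ref{product}. This resembles Ma's use of permutations of a sequence with rapidly decreasing Fourier heights \cite{ma}. Our difficulty is that the table depends on $\theta$, while Corollary \ref{transfer} only supplies tables that can be computed. Lemma \ref{rigid} allows us to compute a suitable table from matrix approximations to finitely many elements of $N$.

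\begin{prop}\label{powers}
Let $N\preceq\R^\U$, let $\theta:N\to N\vt N$ be an embedding, and let $\rho:\Gamma\to U(N)$ have infinite level. Then $\{\theta(\rho(\gamma^n)):n\geq1\}$ is tame.
\end{prop}

\begin{proof}
Put $\sigma:=\theta\circ\rho$. If the conclusion fails, there is a rational $\delta\in(0,1)$ such that
\begin{equation}\label{wild}
\text{for every $r$, there is $j\geq1$ with }\err_r(\sigma(\gamma^j))>\delta.
\end{equation}
Let the integer $\Lambda\geq1$ be a Lipschitz constant for $p_1$ on tuples of contractions, and put $\eta:=\delta/(30\Lambda)$. Take $\kappa$ from Lemma \ref{product} for $p_1$ and $5\eta$, and a rational $\epsilon$ from Lemma \ref{rigid} for $\eta$. Choose a finite tuple $\bar a$ of unitaries in $N$, and rational linear combinations $z_s(\bar a)$ of the tensors $a_l\otimes a_{l'}$, such that
$$\|z_s(\bar a)-\sigma(s)\|_2<\epsilon\quad\text{for }s\in\Sigma.$$

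\emph{An effective family.} Let $\bar b$ be a tuple in $U(d)$ of the same length as $\bar a$. An \textbf{$\ell$-kernel} for $\bar b$ is a positive matrix $X=[X_{g,h}]_{g,h\in\Gamma_\ell}$ over $M_d\otimes M_d$, with diagonal entries $1$, such that
\begin{align*}
\ell\,\|X_{g,h}-X_{e,g^{-1}h}\|_2&\leq1&&\text{whenever }g,h,g^{-1}h\in\Gamma_\ell,\\
\|X_{e,s}-z_s(\bar b)\|_2&\leq\epsilon&&\text{whenever }s\in\Sigma\cap\Gamma_\ell.
\end{align*}
A $0$-kernel always exists. Given an $\ell$-kernel $X$ with $\ell\leq d$, define, for $1\leq n\leq\ell$,
\begin{align*}
r(n)&:=\min\{r\geq n:\err_r(X_{e,\gamma^n})\leq2\eta\},\\
j(n)&:=\min\{j:1\leq j\leq\ell,\ \err_{\kappa(r(n))}(X_{e,\gamma^j})\geq\delta/2\},
\end{align*}
with $j(n):=0$ if the second set is empty. The entries of $X$ are contractions, so they lie in $\mathcal T_{d^2}(M_d)$, and $r(n)\leq d^2$.

Let $S_D$ consist of the tuples $(\rho_0,\bar b,\bar y)$ in $U(D)$ for which there are $d\mid D$, $m$, $\ell$ and $X$ such that:
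\begin{enumerate}
\item $\bar b$ lies in $M_d\otimes1$, and $\rho_0$ is a representation of level $m$ in $M_d\otimes1$;
\item $\ell$ is the largest integer in $[0,d]$ for which $\bar b$ has an $\ell$-kernel, and $X$ is such a kernel;
\item $p_1(\rho_0(\gamma)^n,\bar y)=\rho_0(\gamma)^{j(n)}$ for $1\leq n\leq\min(\ell,m)$.
\end{enumerate}
All the integers involved are bounded computably in terms of $D$. Once they are fixed, the conditions are first-order statements about finitely many matrices. Hence $S$ is an effective family. By Lemma \ref{table}, any $(\rho_0,\bar b)$ in $M_d$ as in (1) extends to a member of some $S_D$.

Every matrix subalgebra of $\R$ is contained in matrix subalgebras that approximate a given finite set as closely as we wish. Consequently $(\rho,\bar a)$ extends to a member of $S(\R)^\U$. By Corollary \ref{transfer}, there is $(\rho',\bar a',\bar y)\in S(\R)^\U$, lying in $N$, such that
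$$\|\rho'(s)-\rho(s)\|_2<\epsilon\quad\text{and}\quad\|z_s(\bar a')-\sigma(s)\|_2<\epsilon\quad\text{for }s\in\Sigma.$$
Fix representatives $(\rho_i',\bar a_i',\bar y_i)\in S(\R)$, with associated data $d_i$, $m_i$, $\ell_i$, $X^i$, $r_i$, $j_i$, and identify $M_{d_i}$ with its image in $\R$.

\emph{The kernels approximate $\sigma$ everywhere.} Put $c:=\rho'(\gamma)$. Lemma \ref{rigid}, applied to $\rho$ and $\rho'$, gives
\begin{equation}\label{close}
\|\theta(c^n)-\sigma(\gamma^n)\|_2=\|c^n-\rho(\gamma^n)\|_2\leq\eta\quad\text{for all }n.
\end{equation}
As $\tau(\rho(\gamma^n))=0$ for $n\geq1$, the unitary $c$ has infinite order. Thus $m_i\to\infty$, and hence $d_i\to\infty$, along $\U$.

Lift each $\sigma(g)$ to unitaries $w_g^i\in\R\vt\R$, with $w_e^i=1$. Let $E_i$ be the conditional expectation onto $M_{d_i}\otimes M_{d_i}$; note that it fixes $z_s(\bar a_i')$. For any fixed $\ell$, the matrix $[E_i((w_g^i)^*w_h^i)]_{g,h\in\Gamma_\ell}$ is an $\ell$-kernel for $\bar a_i'$ for almost all $i$. By the maximality in condition (2), $\ell_i\to\infty$.

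It follows that $\Phi(g):=(X^i_{e,g})_\U$ defines a positive definite map $\Gamma\to(\R\vt\R)^\U$, with $\Phi(e)=1$ and $\|\Phi(s)-\sigma(s)\|_2\leq2\epsilon$ for $s\in\Sigma$. By Lemma \ref{rigid} and \eqref{los},
\begin{equation}\label{faithful}
\big|\lim_\U\err_r(X^i_{e,g})-\err_r(\sigma(g))\big|\leq\eta\quad\text{for all }r\text{ and }g.
\end{equation}

\emph{The contradiction.} Fix $n$ so large that $\err_n(\theta(y))<5\eta$ for every entry $y$ of $\bar y$. For large $r$, we have $\err_r(\sigma(\gamma^n))<\eta$. So \eqref{faithful} shows that $r_i(n)$ is bounded along $\U$, and hence takes a single value $r\geq n$ for almost all $i$. Likewise, by \eqref{wild} and \eqref{faithful}, $j_i(n)$ takes a single value $j\geq1$ for almost all $i$. The definitions of these numbers, together with \eqref{close} and \eqref{faithful}, give
$$\err_r(\theta(c^n))\leq4\eta,\qquad\err_{\kappa(r)}(\theta(c^j))\geq\delta/2-2\eta.$$
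On the other hand, condition (3) gives $p_1(c^n,\bar y)=c^j$ in $N$. Applying $\theta$ and Lemma \ref{product}, we obtain $\err_{\kappa(r)}(\theta(c^j))\leq10\Lambda\eta$. Therefore $\delta/2\leq12\Lambda\eta=2\delta/5$, which is absurd.
\end{proof}

A second table spreads tameness to whole subalgebras.

\begin{prop}\label{dense}
Let $N\equiv\R$ and let $\theta:N\to N\vt N$ be an embedding. For each $k$, the tuples $\bar a$ such that the unit ball of $\theta(W^*(\bar a))$ is tame are dense in $U(N)^k$.
\end{prop}

\begin{proof}
We may assume that $N\preceq\R^\U$ for some $\U$. Fix a computable enumeration $(q_n)_{n\geq1}$ of the $*$-polynomials in $k$ variables over $\mathbb Q(i)$, and let $t_n(\bar a)$ be the Cayley transform of $q_n(\bar a)+q_n(\bar a)^*$. The $t_n(\bar a)$ are $\|\cdot\|_2$-dense in the unitary group of $W^*(\bar a)$.

Let $S_D$ consist of the tuples $(\bar a,\rho,\bar y)$ in $U(D)$ such that, for some $d\mid D$ and some $m\geq d$, the tuple $\bar a$ lies in $M_d\otimes1$, the representation $\rho$ has level $m$ in $M_D$, and
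$$p_1(\rho(\gamma)^n,\bar y)=t_n(\bar a)\quad\text{for }1\leq n\leq m.$$
This is an effective family. By Lemma \ref{table}, every $k$-tuple of unitaries in $\R^\U$ extends to a member of $S(\R)^\U$. By Corollary \ref{transfer}, a dense set of $\bar a\in U(N)^k$ have such an extension $(\bar a,\rho,\bar y)$ in $N$. Fix one, with associated integers $d_i\leq m_i$.

If $m_i$ is bounded along $\U$, then so is $d_i$. In that case $W^*(\bar a)$ is finite-dimensional, and tameness follows from compactness. Otherwise $\rho$ has infinite level, and $\theta(t_n(\bar a))=p_1(\theta(\rho(\gamma^n)),\theta(\bar y))$ for all $n$. These elements form a tame set by Proposition \ref{powers} and Lemma \ref{product}. Hence so does the unitary group of $\theta(W^*(\bar a))$. Every contraction in a finite von Neumann algebra is the mean of two unitaries, so we are done.
\end{proof}

It remains to turn tameness into amenability.

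\begin{lem}\label{corner}
Suppose that $P\subseteq N\vt N$ is a von Neumann subalgebra with tame unit ball. Then there is a finite rank projection $f$ on $L^2(N)$ such that $\|((1-f)\otimes(1-f))x\|_2\leq\frac12$ for every contraction $x\in P$, viewed as a vector in $L^2(N)\otimes L^2(N)$.
\end{lem}

\begin{proof}
If not, we can recursively choose pairwise orthogonal finite rank projections $f_j$ and contractions $x_j\in P$ with $\|(f_j\otimes f_j)x_j\|_2>\frac12$. Take $r$ with $\err_r\leq\frac1{100}$ on the unit ball of $P$. Put $m:=(100r)^2$, and consider the seminorm
$$\nu(\xi):=m^{-1/2}\sum_{j=1}^m\|(f_j\otimes f_j)\xi\|_2.$$
By the Cauchy--Schwarz inequality, $\nu(\xi)\leq\|\xi\|_2$ and $\nu(a\otimes b)\leq m^{-1/2}\|a\|_2\|b\|_2$. Thus $\nu\leq\frac1{50}$ on the unit ball of $P$.

Let $y:=m^{-1/2}\sum_{j\leq m}\varepsilon_jx_j$, where the $\varepsilon_j$ are independent uniform signs. Since $\mathbb E(\varepsilon_jy)=m^{-1/2}x_j$, we have $\mathbb E\,\nu(y)>\frac12$. Expanding $(y^*y)^2$ gives $\mathbb E\,\tau(|y|^4)\leq3$. The truncation $y':=y1_{[0,10]}(|y|)\in P$ satisfies $\|y'\|\leq10$ and $\|y-y'\|_2\leq\tau(|y|^4)^{1/2}/10$. Hence $\mathbb E\,\nu(y)\leq\frac15+\frac{\sqrt3}{10}<\frac12$, a contradiction.
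\end{proof}

A state $\omega$ on an algebra containing $P$ is \textbf{$P$-central} if $\omega(xT)=\omega(Tx)$ for all $x\in P$ and all $T$. The convexity argument below is the one underlying Popa's intertwining technique \cite{popa}.

\begin{thm}\label{central}
Let $N\equiv\R$ and let $\theta:N\to N\vt N$ be an embedding. Then at least one of $\mathbb B(L^2(N))\vt N$ and $N\vt\mathbb B(L^2(N))$ has a $\theta(N)$-central state.
\end{thm}

\begin{proof}
Let $\mathcal M$ be the direct sum of these two algebras, with $N\vt N$ embedded diagonally, and let $\Tr$ be the sum of their usual semifinite traces. For a finite rank projection $f$ on $L^2(N)$, put $\tilde f:=(f\otimes1)\oplus(1\otimes f)$. Let $q$ be the projection onto $\mathbb C1\subseteq L^2(N)$. For $x\in N\vt N$, we have
$$\Tr(x\tilde qx^*)=2\|x\|_2^2,\qquad\Tr(\tilde fx\tilde qx^*)=\|(f\otimes1)x\|_2^2+\|(1\otimes f)x\|_2^2,$$
where $x$ is viewed as a vector on the right-hand sides.

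Take $\bar a$ as in Proposition \ref{dense}, put $P:=\theta(W^*(\bar a))$, and take $f$ from Lemma \ref{corner}. Then $\Tr(\tilde fu\tilde qu^*)\geq\frac34$ for all $u\in U(P)$. Let $b$ be the element of least norm in the closed convex hull of $\{u\tilde qu^*:u\in U(P)\}$ in $L^2(\mathcal M)$. It is a positive contraction that commutes with $P$, and $\Tr(b)\geq\Tr(\tilde fb)\geq\frac34$. By lower semicontinuity of the trace, $\Tr(xbx^*)\leq2\|x\|_2^2$ for $x\in N\vt N$.

So $\omega:=\Tr(b\,\cdot\,)/\Tr(b)$ is a $P$-central state on $\mathcal M$ with $\omega(x^*x)\leq3\|x\|_2^2$ for $x\in N\vt N$. By the Cauchy--Schwarz inequality, for all $u\in U(N)$, $T\in\mathcal M$ and $l$,
$$|\omega(\theta(u)T-T\theta(u))|\leq2\sqrt3\,\|u-a_l\|_2\,\|T\|.$$
Let $\bar a$ approximate larger and larger finite subsets of $U(N)$ more and more closely. Any weak$^*$ cluster point of the resulting states is $\theta(N)$-central. Restrict it to a summand of $\mathcal M$ on which it is nonzero, and normalize.
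\end{proof}

\begin{proof}[Proof of Theorem \ref{crossed}]
Let $N:=B\rtimes G$, with canonical unitaries $v_g$. Apply Theorem \ref{central} to the embedding given by $\theta(bv_g):=bv_g\otimes v_g$. In either case, restricting the central state to the tensor factor $\mathbb B(L^2(N))$ gives a state that is invariant under conjugation by each $v_g$. The decomposition $L^2(N)=\bigoplus_{h\in G}v_hL^2(B)$ defines a copy of $\ell^\infty(G)$ in $\mathbb B(L^2(N))$, on which this conjugation is left translation. Thus $G$ has an invariant mean.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $L(G)\equiv\R$, then $G$ is amenable by Theorem \ref{crossed}, and it is ICC because the class of II$_1$ factors is axiomatizable \cite{mtoa2}.

Conversely, let $G$ be amenable and ICC. Build an increasing sequence that alternates between separable elementary subalgebras of $L(G)$ and algebras of countable subgroups. This yields a countable $G_0\leq G$ with $L(G_0)\preceq L(G)$. Then $L(G_0)$ is a separable amenable II$_1$ factor, so it is isomorphic to $\R$ by \cite{connes}.
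\end{proof}

\section{An application to tensor products}

Jekel asked whether tensor products of tracial von Neumann algebras preserve elementary equivalence (see the introduction of \cite{FG}). Farah and Ghasemi \cite{FG} proved that tensoring with a type I algebra does, and Peterson \cite{peterson} answered the corresponding question for free products in the negative. Theorem \ref{central} gives a negative answer to Jekel's question.

\begin{prop}\label{tensor}
If $N_1$ and $N_2$ are II$_1$ factors with $N_1\vt N_2\equiv\R$, then $N_1$ or $N_2$ is amenable.
\end{prop}

\begin{proof}
Put $N:=N_1\vt N_2$, and let $\theta:N\to N\vt N$ be the tensor product of the inclusions $N_1\subseteq N$ and $N_2\subseteq N$. A $\theta(N)$-central state on $\mathbb B(L^2(N))\vt N$ restricts to an $N_1$-central state on $\mathbb B(L^2(N))$. This is a hypertrace for the factor $N_1$, so $N_1$ is amenable \cite{connes}. The other case of Theorem \ref{central} gives the same conclusion for $N_2$.
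\end{proof}

\begin{cor}
There is a separable II$_1$ factor $N\equiv\R$ such that $N\vt N\not\equiv N\vt\R$. In fact, every separable $N\equiv\R$ with $N\not\cong\R$ has this property.
\end{cor}

\begin{proof}
Such factors exist: take a separable elementary subalgebra of $\R^\U$ containing a copy of $L(\mathbb F_2)$. Any such $N$ is McDuff \cite{mtoa3}, so $N\vt\R\cong N\equiv\R$. It is also nonamenable \cite{connes}, so $N\vt N\not\equiv\R$ by Proposition \ref{tensor}.
\end{proof}

\section{Uniformly amenable groups}

We now write $G\equiv H$ for elementary equivalence of groups. Let $K$ be the algebraic closure of the field with two elements, and let $K'$ be the algebraic closure of $K(t)$. Goldbring \cite{goldbring} observed that $\SL_2(K)$ and $\SL_2(K')$ are elementarily equivalent ICC groups, the first amenable and the second not even inner amenable. Their von Neumann algebras are then distinguished by property Gamma. His argument applies to an amenable ICC group whenever some elementarily equivalent group fails to be inner amenable. Theorem \ref{main} gives the exact condition for such an example to exist.

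A group $G$ is \textbf{uniformly amenable} if, for each $n$, there is $m$ such that every $F\subseteq G$ with $|F|\leq n$ admits a nonempty $T\subseteq G$ with $|T|\leq m$ and $|gT\triangle T|<|T|/n$ for all $g\in F$. The following comes from Keller's work \cite{keller}; see \cite[Section 4]{goldbring}.

\begin{fact}\label{keller}
A group $G$ is uniformly amenable if and only if every group $H\equiv G$ is amenable.
\end{fact}

\begin{cor}
For an amenable ICC group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ is uniformly amenable.
\item $L(H)\equiv L(G)$ for every group $H\equiv G$.
\item $L(H)\equiv L(G)$ for every countable group $H\equiv G$.
\end{enumerate}
\end{cor}

\begin{proof}
Being ICC is expressed by a set of first-order sentences. So, by Theorem \ref{main}, a group $H\equiv G$ satisfies $L(H)\equiv L(G)$ exactly when it is amenable. The equivalence of (1) and (2) is now Fact \ref{keller}. Clearly (2) implies (3). For the converse, note that a nonamenable group has a finitely generated nonamenable subgroup, and hence a countable nonamenable elementary subgroup.
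\end{proof}

For an example in which property Gamma gives no information, let $A:=(\Z/2)\wr\Z$. The groups $\SL_2(K)\times A$ and $\SL_2(K')\times A$ are elementarily equivalent, and both of their von Neumann algebras are McDuff factors. By Theorem \ref{main}, these factors are not elementarily equivalent.

Two nearby questions are not settled by our method. We do not know whether a nonamenable factor $N\equiv\R$ can have a Cartan subalgebra, since a general Cartan inclusion supplies no comultiplication $N\to N\vt N$. Nor do we know whether a group factor can be elementarily equivalent to a matrix ultraproduct \cite[Problem 4]{KE}. Our tables are stored in the commutant of the matrices that they describe, and in a matrix algebra that commutant may be trivial.

\end{document}
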